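# Small monotone CNFs are hard for semantic non-deterministic branching programs with almost logarithmic repetition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct monotone CNFs with $n$ variables and $O(n)$ clauses that require *semantic* non-deterministic read-$d$-times branching programs of size $2^{n^{\Omega(1)}}$ for all $d\le c\log n/(\log\log n)^2$, where $c>0$ is a constant. In such programs only the consistent paths are restricted. Consequently, NP and co-NP differ for Boolean semantic branching programs throughout this range of $d$.

## 1 Introduction

A non-deterministic branching program (NBP) is a *syntactic* $d$-NBP if no path tests a variable more than $d$ times. It is a *semantic* $d$-NBP if this is required only of the paths that some input can follow. We prove an exponential lower bound for semantic $d$-NBPs with $d\le c\log n/(\log\log n)^2$ that compute an explicit family of small monotone CNFs. The negations of these CNFs have syntactic $1$-NBPs of size $O(n\log n)$, so the bound separates NP from co-NP in the semantic model.

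For syntactic programs, Borodin, Razborov and Smolensky [4] proved exponential lower bounds for $d$ up to $\Theta(\log n)$. Jukna [7] separated NP from co-NP, and Jukna and Schnitger [10] obtained a hard CNF, both for repetition up to about $\log n/\log\log n$. Lachish and Razgon [11] reached logarithmic repetition for monotone CNFs with linearly many clauses. They also pointed out that in the Boolean semantic model no super-polynomial bound was known for any function, even for $d=1$.

Semantic lower bounds were first proved over large domains [2, 3, 8], and then for $d=1$ over a three-element domain [5]. The Boolean case of $d=1$ (Research Problem 16.12 in [9]) was settled recently by Pothula [15] and by Xiao and Huang [19], who also allow a small fraction of the variables to be re-read. Their functions are algebraic and include a global parity check. Razgon [17] proved a semantic bound for monotone 3-CNFs under the assumption that part of the input is read obliviously. The Boolean time-space tradeoffs of Ajtai [1] and of Beame, Saks, Sun and Vee [3] concern deterministic and randomized programs.

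These works leave three questions about Boolean semantic $d$-NBPs: (i) can a super-polynomial bound be proved for $d\ge2$, or for growing $d$; (ii) do NP and co-NP differ; and (iii) can a small monotone CNF be hard? We answer all three positively.

Our range of $d$ falls short of the syntactic range of [11] by a factor of $(\log\log n)^2$. The proof needs a bound on the repetition of each variable, and does not apply when only the length of the paths is bounded.

**Overview of result.** An input encodes a *word* over a large alphabet, together with some binary *keys*. The keys forbid a small pseudorandom set of symbols, and the CNF says that the word contains none of them. We cut the accepting paths into segments and fix the endpoints of the segments. The aim is to insert a forbidden symbol into an accepted word.

In a semantic program, the set of variables read by a segment depends on the input. For example, on inputs with exactly half ones, some segments may read the ones and the others the zeros. Then neither group can be changed while the other stays fixed. We overcome this dependence in two steps.

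First, we show that all but $O(d)$ segments can be kept fixed while the word varies over a large subset of a subcube. We fix the segments one small group at a time. Progress is measured by the largest eigenvalue of a Hamming neighbourhood of the surviving inputs.

Second, the few segments that vary read little of a key, so they cannot tell which symbols are forbidden. The fixed segments may together read the whole key, and could conceivably test exactly the variables that stand for forbidden symbols. However, at most $d$ of them test any given variable. By inclusion–exclusion, the event that none of them tests it is a signed sum of events that each involve at most $d$ segments. This event is therefore almost uncorrelated with the symbol being forbidden.

Cutting paths into segments goes back to [4, 13]. Using the first satisfied term of a list as a canonical certificate comes from Razborov's proof of the switching lemma [16]; see also [12]. Eigenvalues of subsets of the cube were used for codes by Friedman and Tillich [6]. Our random walk is Parry's [14], and the forbidden symbols come from Vadhan's local extractors [18].

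**Structure of the paper.** Section 2 fixes the notation. Section 3 defines the CNFs and derives the lower bound from two auxiliary theorems, which are proved in Sections 4 and 5. Section 6 proves the theorem on subcubes used in Section 4. The Appendix contains the decomposition into segments and two lemmas on eigenvalues.

## 2 Preliminaries

**Notation.** Logarithms are to base 2. We write $H$ for Shannon entropy and $H_2$ for the binary entropy function. A *term* is a set of literals, and an assignment *satisfies* it if it makes all of them true. For $x,x'\in\{0,1\}^t$, we identify $x\oplus x'$ with the set of coordinates in which they differ.

**Definition 1 (Semantic $d$-NBP).** An NBP $Z$ is a directed acyclic multigraph with a source and a sink, in which some edges carry literals. It accepts an assignment if the assignment satisfies all the literals on some source-sink path. Its size $|Z|$ is its number of vertices. It is a *semantic $d$-NBP* if, on every source-sink path without opposite literals, each variable occurs at most $d$ times.

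**Parameters.** Throughout, $t=2^\tau$ is a sufficiently large power of two, and
$$r=\tau^7,\qquad \theta=\lceil t^{1/50}\rceil .$$
A *key length* is a power of two $m$ with $t^{1/100}\le m\le t$. There are at most $\tau$ key lengths.

**Local extractors.** We use the following special case of Vadhan's explicit locally computable strong extractors. The min-entropy rate is $1/2$, the output length is $2\tau$, and the error is $t^{-24}$.

**Theorem 1 (Vadhan [18]).** There is $K=t^{O(1)}$ such that, for every key length $m$, there is a polynomial-time computable map $\mathrm{Ext}_m:\{0,1\}^m\times[K]\to\{0,1\}^{2\tau}$ with the following properties.

1. For each $a$, the function $\mathrm{Ext}_m(\cdot,a)$ depends only on a set of $O(\tau)$ positions, computable from $a$ in polynomial time.
2. For every $U\subseteq\{0,1\}^m$ with $|U|\ge2^{m/2}$,
$$\mathbb E_{a\in[K]}\Big|\Pr_{u\in U}[\mathrm{Ext}_m(u,a)=\mathbf 0]-t^{-2}\Big|\le t^{-24}.$$

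By adding unused seed bits, we take the same $K$ for all $m$ and assume $K\ge2t$.

## 3 The main result

**Strategy of the proof.** A small program yields a *dense $d$-system*, which lists the terms that its segments can check. We then consider a random triple consisting of keys, a word, and a second word that supplies replacement symbols. A *plan* describes how to make many replacements while most segments stay fixed. We prove two statements.

1. The triple follows some plan with probability at least $2^{-\theta}$.
2. Each plan is followed with a probability so small that the sum over all plans is below $2^{-\theta}$.

Hence there is no dense $d$-system.

**Definition 2 (The CNF $\varphi_t$).** A *key tuple* $u$ consists of one key $u^m\in\{0,1\}^m$ for every key length $m$. It *forbids* a symbol $a\in[K]$ if $\mathrm{Ext}_m(u^m,a)=\mathbf 0$ for some $m$. A *word* is an element of $[K]^t$.

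The variables of $\varphi_t$ are $y_{s,a}$ for $s\in[t]$, $a\in[K]$, and $z_{m,p,b}$ for each key length $m$, $p\in[m]$, $b\in\{0,1\}$. Consider any $s,a,m$ and any assignment $\alpha$ to the positions read by $\mathrm{Ext}_m(\cdot,a)$ that produces the output $\mathbf 0$. For each such choice, $\varphi_t$ has the clause
$$y_{s,a}\vee\bigvee_p z_{m,p,\alpha_p}.$$

Let $\langle u,v\rangle$ be the assignment in which $y_{s,a}$ is false exactly when $v_s=a$, and $z_{m,p,b}$ is false exactly when $u^m_p=b$. It satisfies $\varphi_t$ if and only if $u$ forbids no symbol of the word $v$. The CNF $\varphi_t$ is monotone, has clauses of width $O(\tau)$, and can be constructed in time $t^{O(1)}$. For a given $m$, the $4m$ literals of the variables $z_{m,p,b}$ are called *$m$-literals*.

**Definition 3 ($d$-system).** A *$d$-system* is a sequence $L_1,\dots,L_r$ of finite ordered lists of terms with two properties.

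1. For each key length $m$, every term contains at most $m/\tau^4$ $m$-literals.
2. If $\langle u,v\rangle$ satisfies terms $T_1\in L_1,\dots,T_r\in L_r$, then it satisfies $\varphi_t$, and every variable occurs in at most $d$ of these terms.

The *support* $F$ is the set of pairs $(u,v)$ for which $\langle u,v\rangle$ satisfies a term of every list. For $(u,v)\in F$, let $T_j(u,v)$ be the first satisfied term of $L_j$. The system is *dense* if a uniformly random pair lies in $F$ with probability at least $2^{2-\theta}$.

**Lemma 1.** Let $d\le\tau$. If $\varphi_t$ has a semantic $d$-NBP of size at most $2^{t^{1/100}}$, then a dense $d$-system exists.

Lemma 1 is proved in Appendix A.

**Definition 4 (Plan).** Let $\Delta$ be an integer with $\theta\le\Delta\le t^{1/10}$, and let $m$ be the key length with $16\Delta\tau\le m<32\Delta\tau$. We call $u^m$ the *active key*. A *plan of dimension $\Delta$* consists of

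- a set $B\subseteq[r]$;
- distinct positions $s_1,\dots,s_\Delta\in[t]$;
- a set $I\subseteq[\Delta]$ with $|I|\ge\Delta/8$;
- a set $\sigma$ of at most $400m/\tau^3$ $m$-literals.

The number of possible sets $\sigma$ is at most
$$(4m+1)^{400m/\tau^3}\le2^{800m/\tau^2}\le2^{\Delta/8}.\tag{1}$$

**Definition 5 (Following a plan).** Fix a $d$-system and a plan. A variable is *unseen* at $(u,v)\in F$ if it occurs in no $T_j(u,v)$ with $j\notin B$. A word $w$ is *admissible* for $u$ if, for every $j\in B$, some term of $L_j$ has all its $m$-literals in $\sigma$ and all its other literals true under $\langle u,w\rangle$. Admissibility does not depend on the active key.

For words $v,v'$, the triple $(u,v,v')$ *follows* the plan if the following hold.

- **(P1)** We have $(u,v)\in F$, the assignment $\langle u,v\rangle$ satisfies $\sigma$, and $y_{s,v_s}$ is unseen at $(u,v)$ for all $s\in\{s_1,\dots,s_\Delta\}$.
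- **(P2)** The variable $y_{s,v'_s}$ is unseen at $(u,v)$ for all $s\in\{s_1,\dots,s_\Delta\}$.
- **(P3)** For every $h\in I$, an admissible word can be obtained from $v$ by replacing $v_s$ with $v'_s$ at $s=s_h$ and at some subset of $s_1,\dots,s_{h-1}$.

In the next two theorems, $u,v,v'$ are uniform and independent.

**Theorem 2.** There is a constant $c_0>0$ such that, for every dense $d$-system with $1\le d\le c_0\tau/(\log\tau)^2$, the triple $(u,v,v')$ follows some plan with probability at least $2^{-\theta}$.

Theorem 2 is proved in Section 4.

**Theorem 3.** For every $d$-system with $d\le\tau/(8\log\tau)$ and every plan of dimension $\Delta$, the triple $(u,v,v')$ follows the plan with probability at most $2t^{-5\Delta/2}$.

Theorem 3 is proved in Section 5.

**Theorem 4.** There are constants $c,\gamma>0$ and a polynomial-time constructible family of monotone CNFs $\Phi_n$ such that the following holds for all sufficiently large $n$. The CNF $\Phi_n$ has $n$ variables and at most $2n$ clauses, each of width $O(\log n)$. Every semantic $d$-NBP computing $\Phi_n$ with $d\le c\log n/(\log\log n)^2$ has size at least $2^{n^\gamma}$.

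**Proof.** Suppose that $d$ satisfies the bounds of Theorems 2 and 3 and that a dense $d$-system exists. By (1) and $r\le\Delta$, the number of plans of dimension $\Delta$ is at most $2^rt^\Delta2^\Delta2^{\Delta/8}\le(8t)^\Delta$. The two theorems give
$$2^{-\theta}\le\sum_{\Delta\ge\theta}2\,(8t^{-3/2})^\Delta,$$
which is false for large $t$. By Lemma 1, every semantic $d$-NBP for $\varphi_t$ has size greater than $2^{t^{1/100}}$.

Let $C$ be a constant such that $\varphi_t$ has at most $t^C$ variables and at most $t^C$ clauses. Given $n$, let $t$ be the largest power of two with $t^C\le n$. Form $\Phi_n$ by padding $\varphi_t$ to $n$ variables, with a positive unit clause for each new variable. Setting the new variables to true turns a semantic $d$-NBP for $\Phi_n$ into one for $\varphi_t$ without increasing its size. Since $t=n^{\Theta(1)}$, the theorem follows. ∎

**Corollary 1.** For $1\le d\le c\log n/(\log\log n)^2$, the class of Boolean functions with polynomial-size semantic $d$-NBPs is not closed under complement.

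**Proof.** A program with one path for each clause, checking that the clause is false, computes $\neg\Phi_n$. It is a syntactic $1$-NBP of size $O(n\log n)$. ∎

## 4 Proof of Theorem 2

We restrict each position of the word to two symbols, so that the words form a Boolean cube and the terms become subcubes. We then show that every dense subset of this cube contains a point that follows a plan.

**Definition 6 ($k$-cover).** A *$k$-cover* of $S_0\subseteq\{0,1\}^t$ consists of $r$ ordered lists of subcubes, each of which covers $S_0$, subject to the following condition. For $x\in S_0$, let $f_j(x)$ be the index of the first subcube in list $j$ that contains $x$. Let $C_j(x)$ be the set of coordinates fixed by that subcube. Then each coordinate must belong to at most $k$ of the sets $C_1(x),\dots,C_r(x)$.

**Theorem 5.** There is a constant $c_1>0$ such that the following holds. Let $S_0\subseteq\{0,1\}^t$ have at least $2^{t-\theta}$ points and a $k$-cover, where $1\le k\le c_1\tau/(\log\tau)^2$. Then there are $B\subseteq[r]$ and $P\subseteq S_0$ such that

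1. $|B|<200k$, and $f_j$ is constant on $P$ for every $j\notin B$;
2. $P$ lies in a subcube of some dimension $\Delta_0\in[4\theta,t^{1/10}]$, and $|P|\ge2^{\Delta_0/4}$.

Theorem 5 is proved in Section 6.

**Proof of Theorem 2.** Choose $u$, words $a^0,a^1$, and $x\in\{0,1\}^t$ uniformly and independently. Let $a^x$ be the word with symbol $a_s^{x_s}$ at position $s$. Put $v=a^x$ and $v'=a^{\bar x}$, where $\bar x$ is the complement of $x$. Then $(u,v,v')$ is uniform.

Fix $u,a^0,a^1$ with $a^0_s\ne a^1_s$ for all $s$. Let $S_0$ be the set of $x$ for which $(u,a^x)\in F$ but $(u,a^x,a^{\bar x})$ follows no plan. We claim that $|S_0|<2^{t-\theta}$.

The claim implies the theorem. Given $(u,v)$, the word $v'$ differs from $v$ in every position with probability at least $1-t/K\ge1/2$. So some plan is followed with probability at least $2^{2-\theta}/2-2^{-\theta}=2^{-\theta}$.

Suppose the claim is false. For each term, the set of $x$ for which $\langle u,a^x\rangle$ satisfies it is empty or a subcube. In the latter case it fixes coordinate $s$ exactly when $y_{s,a_s^0}$ or $y_{s,a_s^1}$ occurs in the term. After the empty sets are discarded, the lists therefore form a $2d$-cover of $S_0$. Take $B$ and $P$ from Theorem 5, with $c_0=c_1/2$.

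Let $s_1,\dots,s_\Delta$ be the coordinates that are not constant on $P$. Then
$$\theta\le\log|P|\le\Delta\le t^{1/10}\qquad\text{and}\qquad|P|\ge2^{\Delta/4}.$$
For $j\notin B$, all points of $P$ have the same first subcube in list $j$, so this subcube fixes none of the $s_h$. Thus both variables corresponding to $s_h$ are unseen at $(u,a^x)$, for every $h$ and every $x\in P$.

Let $m$ be the length of the active key for $\Delta$. For $x\in P$, collect the $m$-literals of the terms $T_j(u,a^x)$ with $j\in B$. There are at most $400d\cdot m/\tau^4\le400m/\tau^3$ of them. By (1), the same set $\sigma$ is obtained on some $P'\subseteq P$ with $|P'|\ge2^{\Delta/8}$. Every word $a^x$ with $x\in P'$ is admissible for these $B$ and $\sigma$.

Now examine the coordinates in the order $s_\Delta,\dots,s_1$. Each time, keep those remaining points of $P'$ that have a most frequent value in the current coordinate. A single point $x$ survives. Let $I$ be the set of $h$ for which some point was discarded at $s_h$. Each step at most halves the set, so $|I|\ge\Delta/8$.

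A point discarded at $s_h$ differs from $x$ at $s_h$ and agrees with $x$ outside $\{s_1,\dots,s_h\}$. This gives (P3). Hence $(u,a^x,a^{\bar x})$ follows the plan $(B;s_1,\dots,s_\Delta;I;\sigma)$, contradicting $x\in S_0$. ∎

## 5 Proof of Theorem 3

Fix the plan, the word $v$, and all keys except the active one. We prove the bound conditionally on these choices. In this section $u\in\{0,1\}^m$ denotes the active key, and the other keys are omitted from the notation.

The first step shows that being unseen is almost uncorrelated with being forbidden.

**Lemma 2.** Let $s\in[t]$. Let $U$ be a set of at least $2^{3m/4}$ keys $u$ with $(u,v)\in F$. Let $N(u,a)$ be $1$ if $y_{s,a}$ is unseen at $(u,v)$, and $0$ otherwise. Put $g(u,a)=\mathbf 1[\mathrm{Ext}_m(u,a)=\mathbf 0]-t^{-2}$. Then
$$\mathbb E_{a\in[K]}\big|\mathbb E_{u\in U}\,N(u,a)g(u,a)\big|\le2t^{-23}.$$

**Proof.** For $Q\subseteq[r]\setminus B$, let $N_Q(u,a)$ indicate that $y_{s,a}$ occurs in $T_j(u,v)$ for all $j\in Q$. The variable occurs in at most $d$ of the terms, so inclusion–exclusion gives the exact identity
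$$N=\sum_{|Q|\le d}(-1)^{|Q|}N_Q .$$
There are at most $(r+1)^d\le t$ summands. It suffices to prove the bound $2t^{-24}$ with $N_Q$ in place of $N$.

The term $T_j(u,v)$ is determined by its $m$-literals. Indeed, if $T_j(u,v)$ and $T_j(u',v)$ have the same $m$-literals, then both assignments satisfy both terms. Each term is the first one satisfied, so they coincide.

Partition $U$ according to the tuple $(T_j(u,v))_{j\in Q}$. The number of classes is at most $(4m+1)^{dm/\tau^4}\le2^{m/8}$. Within a class, $N_Q(u,a)$ depends only on $a$.

The classes with fewer than $2^{m/2}$ keys together contain at most a fraction $2^{m/8+m/2-3m/4}\le t^{-24}$ of $U$. For every other class $U'$, Theorem 1 gives $\mathbb E_a|\mathbb E_{u\in U'}\,g(u,a)|\le t^{-24}$. Since $|g|\le1$, averaging over the classes gives the bound. ∎

**Proof of Theorem 3.** Reveal the independent uniform symbols $a_h=v'_{s_h}$ in the order $h=1,\dots,\Delta$. Let $U_0$ be the set of keys that satisfy (P1). For $h\in I$, the requirement of (P3) at index $h$ depends only on $a_1,\dots,a_h$, and not on $u$.

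If $h\in I$ and this requirement fails, put $U_h=\emptyset$. Otherwise put
$$U_h=\{u\in U_{h-1}: y_{s_h,a_h}\text{ is unseen at }(u,v)\}.$$
The probability of following the plan is $\mathbb E|U_\Delta|/2^m$. We claim that, for $h\in I$ and any $a_1,\dots,a_{h-1}$,
$$\mathbb E_{a_h}|U_h|\le t^{-20}|U_{h-1}|+2^{3m/4}.\tag{2}$$

Let $u\in U_h$, and let $w$ be the admissible word provided at index $h$. The assignments $\langle u,w\rangle$ and $\langle u,v\rangle$ differ only in unseen variables. Hence $\langle u,w\rangle$ satisfies $T_j(u,v)$ for all $j\notin B$. It also satisfies $\sigma$, so by admissibility it satisfies a term of $L_j$ for each $j\in B$. It therefore satisfies $\varphi_t$. Since $w_{s_h}=a_h$, the symbol $a_h$ is not forbidden, and $g(u,a_h)=-t^{-2}$.

Inequality (2) is trivial if $|U_{h-1}|<2^{3m/4}$. Otherwise apply Lemma 2 with $U=U_{h-1}$ and $s=s_h$. Whenever $U_h\ne\emptyset$, the preceding paragraph shows that
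$$\frac{|U_h|}{|U_{h-1}|}=t^2\,\big|\mathbb E_{u\in U_{h-1}}N(u,a_h)g(u,a_h)\big| .$$
The expectation of the left side is thus at most $2t^{-21}$, which proves (2).

The sets $U_h$ decrease with $h$. Using $|I|\ge\Delta/8$ and $m\ge16\Delta\tau$, we get
$$\mathbb E|U_\Delta|/2^m\le t^{-20|I|}+\Delta2^{-m/4}\le t^{-5\Delta/2}+\Delta t^{-4\Delta}\le2t^{-5\Delta/2}.\qquad∎$$

## 6 Proof of Theorem 5

For $S\subseteq\{0,1\}^t$, let $N_D(S)$ be the set of points within Hamming distance $D$ of $S$. For $W\subseteq\{0,1\}^t$, let $\lambda(W)$ be the largest adjacency eigenvalue of the subgraph of the cube induced by $W$. It is monotone in $W$ and at most $t$.

We shrink $S_0$ to sets $S$ on which more and more of the functions $f_j$ are constant. A set $S$ may contain no two adjacent points, so we measure how freely one can move in it by $\lambda(N_D(S))$, with a growing radius $D$. The next two lemmas give the initial value and a way to bound this quantity from below. They are proved in Appendix B.

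**Lemma 3.** If $|S_0|\ge2^{t-\theta}$, then $\lambda(N_\theta(S_0))\ge t/2$.

**Lemma 4.** Let $W_1,\dots,W_p$ be disjoint subsets of the cube and let $L\ge1$ be an integer. Let $Y,Y'$ be identically distributed random points that always lie in a common $W_i$, at distance $\rho\le L$. Then
$$H(Y'\mid Y)+\mathbb E\log(\rho!)\le\mathbb E\rho\cdot\log\max_i\lambda(N_L(W_i))+\log(L+1).$$

The main step is the following.

**Lemma 5.** Let $S\subseteq S_0$ and $J\subseteq[r]$. Let $D\ge1$ be an integer and put $D'=D\tau^6$. Suppose that $D'\le t^{1/10}$ and $\lambda:=\lambda(N_D(S))\ge t^{9/10}$. Then one of the following holds.

- **(a)** $\lambda(N_{D'}(S))\ge2\lambda$.
- **(b)** $|J|\ge200k$, and there are $G\subseteq J$ and $S'\subseteq S$ such that $|G|\ge|J|/(200k)$, every $f_j$ with $j\in G$ is constant on $S'$, and $\lambda(N_{D'}(S'))\ge2^{-27}\lambda$.
- **(c)** $|J|<200k$, and $S$ has at least $2^{\Delta_0/4}$ points in a subcube of some dimension $\Delta_0\in[4D,D']$.

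**Proof of Theorem 5.** Start with $S=S_0$, $J=[r]$ and $D=\theta$, and apply Lemma 5 repeatedly. In case (a), replace $D$ by $D'$. In case (b), replace $(S,J,D)$ by $(S',J\setminus G,D')$. Throughout, $f_j$ is constant on $S$ for all $j\notin J$. In case (c) we stop, and the theorem holds with $B=J$.

Case (b) occurs at most $b=200k\ln r+1=O(k\log\tau)$ times. The eigenvalue starts at $t/2$ or more, by Lemma 3, and never exceeds $t$. So case (a) occurs at most $27b+1$ times. At every stage, therefore,
$$\lambda\ge2^{-27b-1}t\ge t^{9/10}\qquad\text{and}\qquad D'\le\theta\cdot2^{O(k(\log\tau)^2)}\le t^{1/10},$$
provided $c_1$ is small enough. The hypotheses of Lemma 5 continue to hold, and case (c) is eventually reached. ∎

### 6.1 Proof of Lemma 5

We run a random walk in $N_D(S)$ and ask how well its steps, given without their order, determine its midpoint. If they determine it well for many lengths, the walk has unexpectedly many endpoints, which gives (a). Otherwise many possible midpoints lie in one subcube, which gives (b) or (c).

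**The walk.** Let $W$ be a connected component of $N_D(S)$ with largest eigenvalue $\lambda$, and let $\psi$ be a corresponding positive eigenvector. For adjacent $y,y'\in W$, put
$$p(y,y')=\frac{\psi(y')}{\lambda\psi(y)}.$$
These transition probabilities are reversible with respect to the distribution proportional to $\psi^2$. Let $Y_0,Y_1,\dots$ be the stationary walk. By stationarity, each step has conditional entropy $\log\lambda$.

Let $i_s$ be the coordinate flipped in step $s$. Define the *level* of the step to be
$$g_s=\big\lfloor\log\big(\psi(Y_s)/\psi(Y_{s-1})\big)\big\rfloor .$$
The ratio lies in $[1/\lambda,\lambda]$, so there are at most $3\tau$ levels.

Put $\ell_0=20D\tau$ and $L=\ell_02^{\lceil4\log\tau\rceil}$. Then $D+L\le D'\le t^{1/10}$.

Let $\varepsilon$ be the probability that some coordinate is flipped twice in the first $L$ steps. We have $p(y,y')p(y',y)=\lambda^{-2}$. Hence a step whose transition probability exceeds $t^{-1/2}$ has reverse transition probability below $t^{1/2}\lambda^{-2}$. By reversibility, a given step is of this kind with probability at most $t\cdot t^{1/2}\lambda^{-2}\le t^{-3/10}$. The probability that it is not of this kind and repeats an earlier coordinate is at most $Lt^{-1/2}$. Summing over the steps gives
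$$\varepsilon\le2t^{-1/5}.$$

Let $M_\ell$ be the multiset $\{(i_s,g_s):s\le\ell\}$, and put $h(\ell)=H(M_\ell\mid Y_0)$. Given $Y_0$ and $M_\ell$, there are at most $\ell!$ possible walks, so
$$h(\ell)+\log\ell!\ge\ell\log\lambda.\tag{3}$$
Also, $Y_0$ and $M_\ell$ determine $Y_\ell$. By the Markov property and stationarity, $H(M_\ell,M_{2\ell}\mid Y_0)=2h(\ell)$. Therefore
$$H(M_\ell\mid Y_0,M_{2\ell})=2h(\ell)-h(2\ell).\tag{4}$$

**Case 1: the quantity (4) is less than $\ell$ for all $\ell\in\{\ell_0,2\ell_0,4\ell_0,\dots,L/2\}$.**

Put $e(\ell)=(h(\ell)+\log\ell!)/\ell$. For each such $\ell$,
$$e(2\ell)-e(\ell)\ge\frac{\log\binom{2\ell}{\ell}-\ell}{2\ell}\ge\frac13 .$$
Together with (3), this gives $e(L)\ge\log\lambda+\frac43\log\tau$.

If no coordinate is repeated, then $Y_0$ and $Y_L$ determine $M_L$ up to the levels. In any case $M_L$ has at most $(3\tau t)^L$ values. Consequently,
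$$H(Y_L\mid Y_0)\ge h(L)-1-L\log(3\tau)-\varepsilon L\tau,$$
$$\mathbb E\log\big(|Y_0\oplus Y_L|!\big)\ge\log L!-\varepsilon L\tau .$$
Apply Lemma 4 to $Y_0,Y_L$ and the single set $W$, and divide by $L$. Since $N_L(W)\subseteq N_{D'}(S)$,
$$\log\lambda(N_{D'}(S))\ge e(L)-\log(3\tau)-o(1)\ge\log\lambda+1 .$$
This is (a).

**Case 2: the quantity (4) is at least $\ell$ for some $\ell\in[\ell_0,L/2]$.**

Consider the first $2\ell$ steps. Write $\Sigma=(Y_0,M_{2\ell})$ and $Y=Y_\ell$, and let $R$ be the set of flipped coordinates. Then $\Sigma$ determines $R$, and also whether a coordinate was repeated. Fix a map $\pi:W\to S$ that moves every point by distance at most $D$, and put $X=\pi(Y)$.

*Choosing the group.* If $|J|<200k$, put $G=\emptyset$. Otherwise, let $G$ consist of the $\lceil|J|/(200k)\rceil\le|J|/(100k)$ indices $j\in J$ with the smallest values of $\mathbb E|C_j(X)\cap R|$. Let $C=\bigcup_{j\in G}C_j(X)$. Since $\sum_j|C_j(X)\cap R|\le2k\ell$, in both cases
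$$\mathbb E|C\cap R|\le2\ell/100 .$$

Let $\Gamma$ record three things:

- the difference $X\oplus Y$;
- the set $C\cap R$ and the values of $X$ on it;
- the multiset $M_\ell$, but only if some coordinate was repeated.

The first has entropy at most $D\log(t+1)\le\ell/10$. Given $\Sigma$, the second can be written as a string of length $2\ell$ over $\{0,1,*\}$, in which the expected fraction of symbols other than $*$ is at most $1/100$. By subadditivity and concavity, its entropy is at most $2\ell(H_2(0.01)+0.01)<\ell/5$. The third has entropy at most $2\ell\varepsilon$ given $\Sigma$. Hence $H(\Gamma\mid\Sigma)\le\ell/2$.

Given $(\Sigma,\Gamma)$, the variables $Y$ and $M_\ell$ determine each other. The assumption of Case 2 therefore gives
$$H(Y\mid\Sigma,\Gamma)\ge\ell/2.\tag{5}$$

In particular, some value of $(\Sigma,\Gamma)$ admits at least $2^{\ell/2}$ values of $Y$. For this value no coordinate is repeated, so $|R|=2\ell$. Since $X\oplus Y$ is fixed, the corresponding points $X\in S$ are distinct and agree outside $R$. If $|J|<200k$, this proves (c) with $\Delta_0=2\ell$. From now on assume $|J|\ge200k$.

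*Two midpoints.* Draw a second walk, conditionally independent of the first and with the same distribution given $(\Sigma,\Gamma)$. Use primes for its data. Put
$$Q=Y\oplus Y'=X\oplus X'\subseteq R .$$
The points $X,X'$ agree outside $R$, and they agree on $C\cap R=C'\cap R$. So they agree on $C\cup C'$. For $j\in G$, each of them therefore lies in the first subcube of list $j$ that contains the other. It follows that
$$f_j(X)=f_j(X')\qquad\text{for all }j\in G.\tag{6}$$

By (5) and conditional independence,
$$\ell/2\le H(Y'\mid\Sigma,\Gamma,Y)\le H(Q\mid\Sigma)\le2\ell\,H_2\big(\mathbb E|Q|/(2\ell)\big).$$
Since $H_2(1/25)<1/4$, we obtain
$$\mathbb E|Q|\ge2\ell/25.\tag{7}$$

*The entropy of the difference.* We next show that $Y'$ is hard to predict from $Y$ alone. Read the first walk outwards from $Y$, first back to time $0$ and then forward to time $2\ell$. Put $p_s=p(Y_s,Y_{s-1})$ for $s\le\ell$, and $p_s=p(Y_{s-1},Y_s)$ for $s>\ell$. By reversibility, the probability of the walk given $Y$ is $\prod_sp_s$. Its entropy given $Y$ is thus $\mathbb E\sum_s\log(1/p_s)$.

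Let $T=\{s:i_s\in Q\}$. Then $|T|=|Q|$, because $Q$ is empty whenever a coordinate is repeated. Let $\Xi=(T,(i_s)_{s\in T})$. It is determined by $T$, $Q$ and an ordering of $Q$, so
$$H(\Xi\mid Y)\le2\ell+H(Y'\mid Y)+\mathbb E\log(|Q|!).$$

For fixed $Y$ and $\Xi$, the weights $\prod_{s\notin T}p_s$ sum to at most $1$ over the compatible walks. Indeed, they are the probabilities obtained by making the prescribed flips at the steps in $T$, sampling the other steps from $p$, and aborting if we leave $W$. By Gibbs' inequality, the entropy of the walk given $Y$ and $\Xi$ is at most $\mathbb E\sum_{s\notin T}\log(1/p_s)$. The chain rule now gives
$$H(Y'\mid Y)+\mathbb E\log(|Q|!)\ge\mathbb E\sum_{s\in T}\log(1/p_s)-2\ell.\tag{8}$$

We have $\log(1/p_s)\ge\log\lambda+g_s$ for $s\le\ell$, and $\log(1/p_s)\ge\log\lambda-g_s-1$ for $s>\ell$. The two walks share $M_{2\ell}$, including the levels. So the steps of $T$ in the first half correspond to $M_\ell\setminus M'_\ell$, and those in the second half to $M'_\ell\setminus M_\ell$. Hence
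$$\sum_{s\in T,\ s\le\ell}g_s-\sum_{s\in T,\ s>\ell}g_s=\sum_{(i,g)\in M_\ell}g-\sum_{(i,g)\in M'_\ell}g .$$
The right side has expectation zero, because the two walks have the same distribution. From (8) and (7) we conclude that
$$H(Y'\mid Y)+\mathbb E\log(|Q|!)\ge\mathbb E|Q|\cdot(\log\lambda-26).\tag{9}$$

*Conclusion.* Partition $S$ into classes $S_1,\dots,S_p$ according to the values $(f_j)_{j\in G}$, and put $W_i=\pi^{-1}(S_i)$. By (6), the points $Y,Y'$ always lie in a common $W_i$. Also $N_{2\ell}(W_i)\subseteq N_{D'}(S_i)$.

Apply Lemma 4 with distance bound $2\ell$. By (7), its error term $\log(2\ell+1)$ is at most $\mathbb E|Q|$. Comparing with (9), some class satisfies
$$\log\lambda(N_{D'}(S_i))\ge\log\lambda-27 .$$
This is (b). ∎

## Appendix A. Proof of Lemma 1

Apply Theorem 1 with $U=\{0,1\}^m$. A uniform key of length $m$ forbids a uniform symbol with probability at most $2t^{-2}$. By the union bound, a uniform pair $(u,v)$ gives a satisfying assignment of $\varphi_t$ with probability at least $1-2\tau/t\ge1/2$.

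For each such pair, choose an accepting path in the given program $Z$. For every $m$, the path has at most $2dm$ occurrences of $m$-literals. Traverse it, and end the current segment as soon as it contains $\lfloor m/\tau^4\rfloor$ occurrences of $m$-literals for some $m$. Each $m$ causes at most $4d\tau^4$ cuts. So there are at most $4d\tau^5+1\le r$ segments. Add empty segments at the sink to make exactly $r$.

Some sequence $q_0,\dots,q_r$ of segment endpoints occurs for a fraction at least $|Z|^{-r}/2\ge2^{2-\theta}$ of all pairs. Let $L_j$ list, in any order, those sets of literals that are carried by a path from $q_{j-1}$ to $q_j$ and obey condition 1 of Definition 3. The support contains all the pairs with this sequence of endpoints, so it is large enough.

Suppose an assignment satisfies one term from each list. The corresponding paths concatenate to a source-sink path all of whose literals are true. The assignment is accepted. The path has no opposite literals, so each variable occurs on it at most $d$ times. This is condition 2. ∎

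## Appendix B. Proofs of the auxiliary lemmas for Theorem 5

**Proof of Lemma 3.** Let $A$ be the adjacency matrix of the whole cube. The matrix $A^{2\theta}$ is positive semidefinite, and the constant vector is an eigenvector with eigenvalue $t^{2\theta}$. So the number of walks of length $2\theta$ with both ends in $S_0$ is at least $t^{2\theta}|S_0|^2/2^t$.

These walks stay inside $N_\theta(S_0)$, so their number is at most $\lambda(N_\theta(S_0))^{2\theta}|S_0|$. Hence $\lambda(N_\theta(S_0))\ge t/\sqrt2$. ∎

**Proof of Lemma 4.** Put $\Lambda=\max_i\lambda(N_L(W_i))$, and let $A_i$ be the adjacency matrix of $N_L(W_i)$. Taking a Perron vector on each component gives a positive vector $\phi_i$ with $A_i\phi_i\le\Lambda\phi_i$. Define $\phi(y)=\phi_i(y)$ for $y\in W_i$.

Two points of $W_i$ at distance $j\le L$ are joined by $j!$ shortest paths, all inside $N_L(W_i)$. Thus, for $y\in W_i$,
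$$\sum_{y'\in W_i,\ |y\oplus y'|=j}j!\,\phi(y')\le(A_i^j\phi_i)(y)\le\Lambda^j\phi(y).$$
It follows that the numbers
$$q(y'\mid y)=\frac{j!\,\phi(y')}{(L+1)\Lambda^j\phi(y)},\qquad y'\in W_i,\quad j=|y\oplus y'|\le L,$$
sum to at most $1$. Gibbs' inequality gives $H(Y'\mid Y)\le-\mathbb E\log q(Y'\mid Y)$. Since $\mathbb E\log\phi(Y')=\mathbb E\log\phi(Y)$, this is the stated bound. ∎

## References

1. M. Ajtai. A non-linear time lower bound for Boolean branching programs. *Theory of Computing* 1, 2005.
2. P. Beame, T. S. Jayram, M. Saks. Time-space tradeoffs for branching programs. *J. Comput. Syst. Sci.* 63, 2001.
3. P. Beame, M. Saks, X. Sun, E. Vee. Time-space trade-off lower bounds for randomized computation of decision problems. *J. ACM* 50, 2003.
4. A. Borodin, A. Razborov, R. Smolensky. On lower bounds for read-$k$-times branching programs. *Computational Complexity* 3, 1993.
5. S. Cook, J. Edmonds, V. Medabalimi, T. Pitassi. Lower bounds for nondeterministic semantic read-once branching programs. *ICALP*, 2016.
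6. J. Friedman, J.-P. Tillich. Generalized Alon–Boppana theorems and error-correcting codes. *SIAM J. Discrete Math.* 19, 2005.
7. S. Jukna. A note on read-$k$ times branching programs. *RAIRO Theor. Inform. Appl.* 29, 1995.
8. S. Jukna. A nondeterministic space-time tradeoff for linear codes. *Inform. Process. Lett.* 109, 2009.
9. S. Jukna. *Boolean Function Complexity: Advances and Frontiers*. Springer, 2012.
10. S. Jukna, G. Schnitger. Triangle-freeness is hard to detect. *Combin. Probab. Comput.* 11, 2002.
11. O. Lachish, I. Razgon. Non-deterministic branching programs with logarithmic repetition cannot efficiently compute small monotone CNFs. arXiv:1604.01560, 2016.
12. S. Lovett, K. Wu, J. Zhang. Decision list compression by mild random restrictions. *STOC*, 2020.
13. E. A. Okol'nishnikova. On lower bounds for branching programs. *Siberian Adv. Math.* 3, 1993.
14. W. Parry. Intrinsic Markov chains. *Trans. Amer. Math. Soc.* 112, 1964.
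15. A. R. Pothula. An exponential size lower bound for Boolean semantic read-once nondeterministic branching programs. Repository, December 2026, as reported in [19].
16. A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In *Feasible Mathematics II*, 1995.
17. I. Razgon. Two types of branching programs with bounded repetition that cannot efficiently compute monotone 3-CNFs. arXiv:1510.05486, 2015.
18. S. Vadhan. Constructing locally computable extractors and cryptosystems in the bounded-storage model. *J. Cryptology* 17, 2004.
19. C. Xiao, L. Huang. An explicit exponential lower bound for Boolean semantic read-once nondeterministic branching programs. arXiv:2612.38952, 2026.
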